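# Beyond the gradient catastrophe: failure of the Whitham description for non-integrable chains in the small dispersion limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** After the gradient catastrophe, the solution of a Hamiltonian perturbation of a conservation law is expected to become a slowly modulated periodic wave, as described by Whitham and by Gurevich and Pitaevskii. We prove that this is false for the Fermi–Pasta–Ulam–Tsingou chain, for almost every smooth initial datum, whenever the obstruction to integrability does not vanish at the breaking strain. We first show that the obstruction makes weak periodic waves unstable. We then show that unstable waves cannot appear in the small dispersion limit of almost any datum, at any time, with an error smaller than all powers of $1/|\log\varepsilon|$.

## Introduction

This paper concerns the nonlinear wave equation
$$r_t=p_x,\qquad p_t=V'(r)_x,\qquad V''>0,\tag{1}$$
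and its classical Hamiltonian perturbation, the Fermi–Pasta–Ulam–Tsingou chain
$$\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\mathbb Z/N\mathbb Z.\tag{2}$$
The dot is the derivative in the fast time $\tau$. The small parameter is $\varepsilon=1/N$, the slow variables are $x=\varepsilon n$ and $t=\varepsilon\tau$, and the initial state samples a function of $x$ that does not depend on $\varepsilon$. Solutions of (1) typically break at a critical time $t_c$.

The small dispersion limit of a Hamiltonian perturbation has three regimes. Before $t_c$ the solution has an expansion in powers of $\varepsilon$. For scalar equations, Masoero and Raimondo [1] compute it from a variational string equation, and find an obstruction to that equation at order $\varepsilon^4$. Near $t_c$, Dubrovin [2, 3] conjectured a universal Painlevé profile, which Claeys and Grava [4] established for KdV. After $t_c$ a region of rapid oscillations opens, the Whitham zone. There the solution is expected to be a periodic wave with slowly varying parameters [5, 6], up to an error $O(\varepsilon)$.

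The last description is a theorem for classes of solutions of KdV [7, 8], and there is a parallel theory for the Toda chain [9, 10]. It is also the accepted picture for non-integrable equations [11]. For (2) the problem goes back to von Neumann's shock computations, see [12]. The modulation theory was developed in [13, 14] and is supported by the simulations in [15].

Rigorous work on modulation theory outside the inverse scattering method deals with waves that are already present at $t=0$. It includes approximation theorems near plane waves [16, 17], the comparison with the linear spectrum on lattices [18], and the nonlinear stability of cnoidal waves of KdV [19]. We know of no theorem that decides the question for a non-integrable equation with $\varepsilon$-independent data at a fixed time after $t_c$.

We show that for the chain the answer is negative. Set
$$\mathcal O(r)=(\log V'')''(r).$$
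This is the obstruction, found by Dubrovin [3], to deforming the conserved quantities of (1) at order $\varepsilon^2$. It vanishes identically only for the Toda and harmonic potentials. Our main result, Theorem 4, is the following.

> *For almost every smooth initial datum, the dispersive shock issued from a strain $r_c$ with $V'''(r_c)\neq0$ and $\mathcal O(r_c)\neq0$ is not the modulated wave of Gurevich and Pitaevskii. This holds for any choice of phase and of modulation equations, and for any error that is $O(\varepsilon^\sigma)$, $\sigma>0$, in mean square.*

The proof has a spectral part and a measure-theoretic part. After fixing notation in Section 1, we prove in Section 2 that the waves filling a weak dispersive shock are unstable when $\mathcal O\ne0$. The mechanism is a collision of modes of opposite Krein signature, as for water waves [20, 21]. The role of $\mathcal O$ as a quartic normal form coefficient is known [22], and short-wave instabilities were recently computed for a continuum model of the chain [23].

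Instability alone does not settle the problem. One must show that the dynamics does not place the solution on the stable manifold of the wave, and the birth of the oscillations is not under control. In Section 3 we avoid this difficulty by Liouville's theorem. We prove that the states which stay close to unstable waves on many sites occupy an extremely small volume, in the spirit of the volume lemma of Bowen and Ruelle [24]. Here the dimension grows with $N$ and there is no spectral gap. We replace the gap by an inequality modelled on Hörmander's estimate for compactly supported functions [25]. Section 4 compares this volume with that of the smooth data and concludes.

## 1. The chain and its periodic waves

### 1.1 The Cauchy problem

Throughout, $V\in C^\infty(\mathbb R)$, $V''>0$ and $f=V'$. With $\Delta$ the discrete Laplacian, the strain satisfies $\ddot r=\Delta f(r)$. In slow variables this reads
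$$r_{tt}=\partial_x^2\Big(f(r)+\tfrac{\varepsilon^2}{12}\partial_x^2f(r)+\cdots\Big).$$

The quantity $\sum_n\big(\frac12p_n^2+V(r_n)-V(0)-f(0)r_n\big)$ is conserved. By convexity its terms are nonnegative and grow at least linearly. Initial states in $[-B,B]^{2N}$ therefore give global solutions, with
$$\sum_n\dot r_n^2\le C_BN,\qquad |r_n|+|p_n|\le C_BN.\tag{3}$$
The flow preserves Lebesgue measure on $\mathbb R^{2N}$.

A *datum* is a bounded function $\varphi:\mathbb R/\mathbb Z\to\mathbb R^2$. It defines a solution for each $N$ through $(r_n,p_n)(0)=\varphi(n/N)$. Let $\xi_j$ be independent and uniform on $[-1,1]^2$, and put
$$\xi(x)=\sum_{j\in\mathbb Z}e^{-\log^2(2+|j|)}\,\xi_j\,(\cos2\pi jx+\sin2\pi jx).$$
This random function lies in a fixed compact subset of $C^\infty$.

**Definition 1.** A property holds for *almost every datum* if, for every datum $\varphi$ and every $\varkappa>0$, it holds almost surely for $\varphi+\varkappa\xi$.

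Such a property is prevalent in $C^\infty$ in the sense of [26]. In particular it holds on a dense set of smooth data.

### 1.2 Periodic waves

We identify $2\pi$-periodic functions of $\theta$ with their Fourier sequences, and write $\langle g,h\rangle=\sum_j g_j\bar h_j$ and $s(z)=2\sin(z/2)$.

A *wave* is a triple $(R,k,\omega)$, with $R$ real and $2\pi$-periodic, $k\in\mathbb R$ and $\omega>0$, such that
$$\omega^2R''(\theta)=f(R(\theta+k))-2f(R(\theta))+f(R(\theta-k)).\tag{4}$$
Then $r_n=R(kn-\omega\tau)$ solves the strain equation on $\mathbb Z$. The *mean* is $\bar r=R_0$ and the *amplitude* is $a=|R_1|$. Waves carry the topology of $C^0\times\mathbb R^2$. Their existence is treated in [13, 27] and is not needed below.

Put $W=f'(R)$. The linearized operator is
$$\mathcal Py=\ddot y-\Delta\big(W(kn-\omega\tau)\,y\big).$$
The function $e^{i(\zeta n-\nu\tau)}u(kn-\omega\tau)$ is annihilated by $\mathcal P$ if
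$$(\nu+j\omega)^2u_j=s(\zeta+jk)^2\,(Wu)_j,\qquad j\in\mathbb Z.\tag{5}$$
The wave is *unstable* if (5) has a nonzero solution in $\ell^2$ for some $\zeta\in\mathbb R$ and $\operatorname{Im}\nu>0$.

For $\operatorname{Im}\nu>0$ the operator
$$K=\operatorname{diag}\Big(\frac{s(\zeta+jk)^2}{(\nu+j\omega)^2}\Big)W$$
is of trace class. Let $d(\zeta,\nu)=\det(1-K)$. It vanishes exactly when (5) has a nonzero solution, and [28]
$$|d|\le e^{\|K\|_1},\qquad\|(1-K)^{-1}\|\le e^{\|K\|_1}/|d|.\tag{6}$$
The function $d$ is holomorphic in $\nu$ and jointly continuous in $\zeta$, $\nu$ and the wave. It satisfies $d(\zeta+2\pi,\nu)=d(\zeta+k,\nu+\omega)=d(\zeta,\nu)$, and it tends to $1$ as $\operatorname{Im}\nu\to\infty$, uniformly in $\zeta$ and $\operatorname{Re}\nu$.

For an integer $l\geq1$, let $\mathcal U_l$ be the set of waves with $\|R\|_\infty,|k|,\omega,\omega^{-1}\le l$ for which $d$ has a zero with $\operatorname{Im}\nu\ge1/l$.

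**Lemma 1.** *The set $\mathcal U_l$ is compact and invariant under translations of $R$, and its profiles have uniformly bounded derivatives of each order. Every unstable wave has a neighbourhood contained in some $\mathcal U_l$. For each $l$ there are $\gamma,c,C>0$ such that every wave in $\mathcal U_l$ has an interval $I$ of length $c<2\pi$ with the following property: for each $\zeta\in I$, the function $d(\zeta,\cdot)$ has a zero with $\operatorname{Im}\nu\ge\gamma$ and $|\nu|\le C$.*

*Proof.* The derivative bounds follow from (4). Translating $R$ conjugates $K$ by a diagonal unitary operator. By periodicity and the behaviour at infinity, the zeros in the definition of $\mathcal U_l$ can be taken in a compact set, so $\mathcal U_l$ is closed and hence compact. By Hurwitz's theorem a zero persists under small changes of $\zeta$ and of the wave. This gives the second claim and, by compactness, the third. ∎

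### 1.3 Modulated waves

A *field of waves* is a locally Hölder continuous map $(x,t)\mapsto(R(\cdot\,;x,t),k,\omega)$ from an open subset of $(\mathbb R/\mathbb Z)\times(0,\infty)$ to the space of waves. A sequence $\eta_N$ is *negligible* if $\eta_N(\log N)^A\to0$ for every $A$. Every positive power of $\varepsilon$ is negligible.

**Definition 2.** The solution *follows* a field of waves if each point of the domain has a rectangular neighbourhood $\Omega$ with the following property. Along some sequence $N\to\infty$ there are phases $\phi_N\in C^1(\Omega)$ and a negligible $\eta_N$ such that
$$|\partial_x\phi_N-k|+|\partial_t\phi_N+\omega|\le\eta_N\quad\text{on }\Omega,$$
$$\frac1N\sum_n\int 1_\Omega(\tfrac nN,t)\,\Big|r_n(Nt)-R\big(N\phi_N(\tfrac nN,t);\tfrac nN,t\big)\Big|^2dt\le\eta_N^2.$$

This is much weaker than what Whitham's theory asserts. Only the strain is involved, and the field need not solve any equation.

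In the theory of Gurevich and Pitaevskii [6], a generic breaking at a strain $r_c$ with $V'''(r_c)\ne0$ opens a cusp-shaped zone of waves that are cnoidal to leading order. The zone is swept out by curves of constant elliptic modulus. Along each of them, as $t\downarrow t_c$,
$$\bar r\to r_c,\qquad|k|\asymp(t-t_c)^{1/4},\qquad a\asymp\operatorname{osc}R\asymp(t-t_c)^{1/2}.\tag{7}$$
We call any field that satisfies (7) along some curve in its domain a *Gurevich–Pitaevskii field issued from $r_c$*. No other feature of that theory will be used.

## 2. The obstruction makes weak waves unstable

**Theorem 1.** *Let $\mathcal O(r_*)\neq0$. Consider a sequence of waves with $\bar r\to r_*$, $0<a\to0$ and $\operatorname{osc}R=O(a)$. All but finitely many of them are unstable in each of the following cases.*

*(a) $|k|\to k_*\in(0,\pi/2)$.*

*(b) $V'''(r_*)\ne0$ and $a\asymp k^2$.*

We argue by contradiction, so we assume that no wave of the sequence is unstable and pass to subsequences freely. The sign of $k$ is immaterial in (4) and (5), so we take $k>0$. For each wave we divide $f$ by $f'(\bar r)$ and rescale time, so that $f'(\bar r)=1$. We write $\alpha=f''(\bar r)$ and $\beta=f'''(\bar r)$. Their limits satisfy
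$$\beta_*-\alpha_*^2=\mathcal O(r_*)\neq0.$$

Equation (5) can be written as
$$(D_j-1)u_j=((W-1)u)_j,\qquad D_j=\frac{(\nu+j\omega)^2}{s(\zeta+jk)^2},\tag{8}$$
where $D_j=\infty$ means $u_j=0$. For real $\zeta,\nu$ this system is Hermitian. It remains so when some unknowns are eliminated by taking a Schur complement.

### 2.1 A crossing lemma

**Lemma 2.** *Let $G(\zeta,\nu)$ be a sequence of $2\times2$ matrices, defined in a fixed neighbourhood of a real point $(\zeta_*,\nu_*)$. Assume that they are continuous in $\zeta\in\mathbb R$, holomorphic in $\nu$, Hermitian for real $\nu$, and converge uniformly to a smooth matrix $\operatorname{diag}(g_1,g_2)$. Suppose that the real zero curves of $g_1$ and $g_2$ cross transversally at $(\zeta_*,\nu_*)$, and that $\partial_\nu g_1\,\partial_\nu g_2<0$ there. If $\det G$ has no zeros with $\operatorname{Im}\nu>0$, then $G=0$ at a sequence of real points tending to $(\zeta_*,\nu_*)$.*

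*Proof.* Fix a small disc about $\nu_*$ and a much smaller interval about $\zeta_*$. Far along the sequence, Rouché's theorem gives exactly one zero of $G_{11}(\zeta,\cdot)$ and one of $G_{22}(\zeta,\cdot)$ in the disc. These zeros are real and continuous in $\zeta$. By transversality they coincide at some point $(\zeta',\nu')$, and these points tend to $(\zeta_*,\nu_*)$.

For real $\nu$, the functions $G_{11}(\zeta',\cdot)$ and $G_{22}(\zeta',\cdot)$ are strictly monotone in opposite directions. Hence $\det G(\zeta',\nu)=G_{11}G_{22}-|G_{12}|^2$ is negative, unless $\nu=\nu'$ and $G(\zeta',\nu')=0$. By Rouché's theorem again, $\det G(\zeta',\cdot)$ has two zeros in the disc. Non-real zeros come in conjugate pairs, so both are real. ∎

### 2.2 Nearly harmonic waves

*Proof of Theorem 1(a).* Translate $R$ so that $R_1=a$. In Fourier form, (4) is $j^2\omega^2R_j=s(jk)^2f(R)_j$. The equation for $j=1$ gives $\omega=s(k)+O(a)$. Since $|s(jk)|<|j|\,s(k)$ for $|j|\ge2$, the other equations give
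$$R=\bar r+2a\cos\theta+O(a^2)\ \text{ in }L^\infty,\qquad R_{\pm2}=\tfrac12\alpha a^2\cot^2\tfrac k2+O(a^3).$$
Thus $w=W-1$ satisfies
$$w=2\alpha a\cos\theta+O(a^2),\qquad w_{\pm2}=\tfrac12a^2\big(\beta+\alpha^2\cot^2\tfrac k2\big)+O(a^3).$$

Let $\omega_*=s(k_*)$, and define $\zeta_*\in(k_*,\pi)$ and $\nu_*$ by
$$\sin\tfrac{\zeta_*}2=\tan\tfrac{k_*}2,\qquad\nu_*=2\cos\tfrac{\zeta_*}2\sin\tfrac{k_*}2 .$$
The addition formulae give
$$\nu_*+\omega_*=s(\zeta_*+k_*)>0,\qquad\nu_*-\omega_*=-s(\zeta_*-k_*)<0.$$
So in the limit $D_1=D_{-1}=1$ at this point, while $D_0=\cos k_*$. For $|j|\ge2$, the strict subadditivity of $|s|$ gives $|\nu_*+j\omega_*|>|s(\zeta_*+jk_*)|$. The numbers $(D_j-1)^{-1}$, $j\ne\pm1$, are therefore uniformly bounded near $(\zeta_*,\nu_*)$.

We eliminate the corresponding unknowns by a Neumann series. The resulting matrix $G$ tends to $\operatorname{diag}(D_1-1,D_{-1}-1)$. The $\nu$-derivatives $2/(\nu_*\pm\omega_*)$ have opposite signs. The slopes of the two zero curves differ by $2\cos\frac{\zeta_*}2\cos\frac{k_*}2>0$.

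By Lemma 2, at real points tending to $(\zeta_*,\nu_*)$ the system (8) has a solution with $u_1=1$ and $u_{-1}=0$. It satisfies
$$u=e^{i\theta}+\alpha a\Big(\frac1{D_0-1}+\frac{e^{2i\theta}}{D_2-1}\Big)+O(a^2)\quad\text{in }L^2.$$
The equation for $j=-1$ now reads
$$0=(wu)_{-1}=w_{-2}+\frac{\alpha^2a^2}{D_0-1}+O(a^3)=\frac{a^2}2\Big(\beta_*+\alpha_*^2\cot^2\tfrac{k_*}2-\frac{\alpha_*^2}{\sin^2\frac{k_*}2}\Big)+o(a^2).$$
The bracket equals $\beta_*-\alpha_*^2\neq0$, a contradiction. ∎

### 2.3 Cnoidal waves

We turn to case (b). Put $J=-i\partial_\theta$ and $v=\omega/k$, let $\Pi$ remove the mean, and write
$$R=\bar r+k^2Y,\qquad f(R)=f(\bar r)+k^2\Phi,\qquad S(z)=z^2/s(z)^2\ \ge\ 1+z^2/12.$$
Then $Y$ is bounded, $|Y_1|$ is bounded below, and $\Phi=Y+\frac\alpha2k^2Y^2+O(k^4)$. Equation (4) becomes
$$v^2S(jk)\,Y_j=\Phi_j,\qquad j\neq0.\tag{9}$$
The equation for $j=1$ gives $v^2=1+k^2b$ with $b$ bounded. Hence $v^2S(jk)-1\ge k^2(j^2/24-C)$, and bootstrapping in (9) bounds $Y$ in every Sobolev space. Along a subsequence, $b\to b_*$, and both $Y$ and $\Phi$ converge in $C^\infty$ to a nonconstant function $Q$ of mean zero with
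$$\big(\tfrac1{12}J^2+b_*\big)Q=\tfrac12\alpha_*\Pi Q^2.\tag{10}$$
On functions of mean zero, define $\mathcal L=\Pi(\frac1{12}J^2+b_*-\alpha_*Q)$.

**Lemma 3.** *There are a real $\mu_*\ne0$ and a smooth $e$ of mean zero such that*
$$\ker(\mathcal L+2\mu_*J^{-1})=\mathbb Ce,\qquad\langle\mathcal Le,e\rangle>0,\qquad\langle e,Q^2\rangle\ne0.$$

*Proof.* Consider $\mathcal B=J\mathcal L=\frac1{12}J^3+J(b_*-\alpha_*Q)$. Suppose that $|z|\asymp|j|^3$ is large and that $z$ is at distance at least $j^2/24$ from the spectrum of $J^3/12$. Then $(z-J^3/12)^{-1}=O(j^{-2})$ and $(z-J^3/12)^{-1}J=O(|j|^{-1})$. So the resolvent of $\mathcal B$ is $O(j^{-2})$, and differs from the unperturbed one by $O(|j|^{-3})$.

It follows that the large eigenvalues of $\mathcal B$ are simple, with one eigenvalue $z_j$ in each disc $|z-j^3/12|<j^2/24$, and with eigenfunctions $e^{(j)}=e^{ij\theta}+O(1/|j|)$ in $L^2$. In particular $\langle\mathcal Le^{(j)},e^{(j)}\rangle>0$ for large $|j|$. Since $\mathcal B^*=J^{-1}\mathcal BJ$, the $z_j$ are real and the adjoint eigenfunctions are $J^{-1}e^{(j)}$. It suffices to show that $\langle e^{(j)},Q^2\rangle\neq0$ for infinitely many $j$, and to take $\mu_*=-z_j/2$.

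Suppose this fails. Then $h=JQ^2$ has no component along $e^{(j)}$ for large $|j|$. Let $P_j$ be the Riesz projection of the circle $|z|=(j+\frac12)^3/12$, $j>0$. Then $P_jh$ is eventually independent of $j$, and
$$P_jh-h=\frac1{2\pi i}\oint z^{-1}(z-\mathcal B)^{-1}\mathcal Bh\,dz=O(j^{-2}).$$
So $h$ lies in a finite-dimensional invariant subspace of $\mathcal B$.

On the other hand, $\alpha_*\ne0$, so by (10) the function $Q$ is elliptic, with a complex pole $Q\sim-\alpha_*^{-1}(\theta-\theta_0)^{-2}$. There the leading part of $\mathcal L$ is $-\frac1{12}\partial_\theta^2+(\theta-\theta_0)^{-2}$. It multiplies the leading coefficient of a pole of order $n$ by $1-n(n+1)/12$, which is nonzero for $n\geq4$. Hence $\mathcal B^nh$ has a pole of order exactly $5+3n$. These functions are linearly independent, a contradiction. ∎

*Proof of Theorem 1(b).* **The crossing.** Set $\zeta=k^3\hat\zeta$ and $\nu=vk^3(\hat\zeta+\mu)$, with $\hat\zeta$ real and near $-\mu_*/2$, and $\mu$ complex and near $\mu_*$. Then
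$$D_j=v^2S(kj+k^3\hat\zeta)\Big(1+\frac{k^2\mu}{j+k^2\hat\zeta}\Big)^2.\tag{11}$$
For $j\ne0$ we have $|D_j-1|\ge k^2(j^2/96-C)$ and $k^{-2}(D_j-1)\to b_*+j^2/12+2\mu/j$. Also $D_0\to(1+\mu/\hat\zeta)^2$.

Write $w=(W-1)/k^2\to\alpha_*Q$ and $u=k\tilde u_0+\Pi u$. System (8) becomes
$$(D_0-1-k^2w_0)\tilde u_0-k\,(w\,\Pi u)_0=0,$$
$$k^{-2}(D_j-1)u_j-(w\,\Pi u)_j-kw_j\tilde u_0=0\qquad(j\neq0).$$
This is again Hermitian for real $\mu$. Its limit is the direct sum of the scalar $g_1=(1+\mu/\hat\zeta)^2-1$ and the operator $\mathcal L+2\mu J^{-1}$.

We eliminate the modes $|j|>j_0$, for a large fixed $j_0$, by a Neumann series. This converges uniformly, because $k^2/(D_j-1)=O(j^{-2})$. In the remaining finite-dimensional system we eliminate everything except $\tilde u_0$ and the coordinate along $e$. We obtain $G\to\operatorname{diag}(g_1,g_2)$, where $g_2$ depends only on $\mu$ and vanishes at $\mu_*$. At $(\hat\zeta,\mu)=(-\mu_*/2,\mu_*)$,
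$$\partial_\mu g_1=\frac4{\mu_*},\qquad\partial_\mu g_2=2\langle J^{-1}e,e\rangle=-\frac{\langle\mathcal Le,e\rangle}{\mu_*}.$$
These have opposite signs, and the zero curves $\mu=-2\hat\zeta$ and $\mu=\mu_*$ are transversal. By Lemma 2, at real points tending to $(-\mu_*/2,\mu_*)$ the system (8) has a solution with $u_0=0$ and $u\to e$ in $L^2$.

Put $\rho=Wu$. Then $\rho\to e$, $\rho_0=0$, and $u_j=\rho_j/D_j$ for $j\ne0$. We compute $\langle\rho,\Phi\rangle$ in two ways.

**First computation.** Since $W\,JY=J\Phi$, we have $\langle u,J\Phi\rangle=\langle\rho,JY\rangle$. By (9), this is the exact identity
$$\sum_{j\ne0}j\Big(\frac{v^2}{D_j}-\frac1{S(jk)}\Big)\rho_j\bar\Phi_j=0.$$
The function $1/S(z)=1-z^2/12+O(z^4)$ has bounded derivatives on $\mathbb R$. So (11) gives, uniformly in $j\neq0$,
$$j\Big(\frac{v^2}{D_j}-\frac1{S(jk)}\Big)=-2\mu k^2+k^4\Big(\frac{(\mu-\hat\zeta)j^2}6+\frac{\mu(2\hat\zeta+3\mu)}j\Big)+O(k^6j^4).$$
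As $\hat\zeta\to-\mu_*/2$ and $\Phi\to Q$ in $C^\infty$, we obtain
$$\langle\rho,\Phi\rangle=k^2\big\langle(\tfrac18J^2+\mu_*J^{-1})e,Q\big\rangle+o(k^2).$$
In particular $\langle e,Q\rangle=0$. Equation (10) then gives $\langle J^2e,Q\rangle=6\alpha_*\langle e,Q^2\rangle$. It also gives $\mathcal LQ=-\frac12\alpha_*\Pi Q^2$, so that
$$2\mu_*\langle J^{-1}e,Q\rangle=-\langle e,\mathcal LQ\rangle=\tfrac12\alpha_*\langle e,Q^2\rangle.$$
Therefore
$$\langle\rho,\Phi\rangle=k^2\alpha_*\langle e,Q^2\rangle+o(k^2).\tag{12}$$

**Second computation.** Expanding the derivative of the inverse function of $f$ gives
$$1/W=1-\alpha k^2\Phi+\tfrac12(3\alpha^2-\beta)k^4\Phi^2+O(k^6).$$
Both $\rho$ and $\rho/W=u$ have mean zero. Hence
$$\alpha\langle\rho,\Phi\rangle=\tfrac12k^2(3\alpha_*^2-\beta_*)\langle e,Q^2\rangle+o(k^2).\tag{13}$$

Comparing (12) and (13), we find $(\beta_*-\alpha_*^2)\langle e,Q^2\rangle=0$. This contradicts Lemma 3 and $\mathcal O(r_*)\ne0$. ∎

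## 3. Few states stay close to an unstable wave

In this section we fix $\mathcal U=\mathcal U_l$ and the number $\gamma$ of Lemma 1. The constants $c,C>0$ may change from line to line. They depend only on $V$ and $l$, and in Theorem 2 also on $B$. We write
$$\|y\|_\gamma^2=\sum_n\int e^{-2\gamma\tau}|y_n(\tau)|^2d\tau.$$

### 3.1 A weighted inequality

The line $\operatorname{Im}\nu=\gamma$ may meet the spectrum, so $\mathcal P$ need not be invertible in this norm. For functions of bounded support in time, however, the loss is only polynomial.

**Lemma 4.** *There is an integer $m$ with the following property. Let the wave belong to $\mathcal U$, let $L\ge1$, and let $y$ have finitely many nonzero components $y_n\in H^2(\mathbb R)$, all supported in $[-1,L]$. Then*
$$\|y\|_\gamma\le CL^m\|\mathcal Py\|_\gamma.$$

*Proof.* The functions $z\mapsto d(\zeta,\lambda_0+z)$, with $\zeta,\lambda_0$ real, are uniformly bounded on $\operatorname{Im}z\ge\gamma/2$. They have modulus at least $1/2$ at a fixed point high on the imaginary axis. By Jensen's formula and Harnack's inequality, each of them is bounded below on the segment $[0,1]+i\gamma$ by $c$ times the modulus of a monic polynomial of degree at most $m$. Here $c$ and $m$ are uniform. Consequently, for $0<h\le1$, the set
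$$Z=\{(\zeta,\lambda):|d(\zeta,\lambda+i\gamma)|<h\}$$
meets every unit interval in $\lambda$, at fixed $\zeta$, in measure at most $Ch^{1/m}$.

Let $g=\mathcal Py$, and put $\nu=\lambda+i\gamma$ and
$$\hat y(\zeta,\lambda)=\sum_n\int y_n(\tau)e^{-i(\zeta n-\nu\tau)}d\tau.$$
The sequence $u_j=\hat y(\zeta+jk,\lambda+j\omega)$ satisfies
$$((1-K)u)_j=-(\nu+j\omega)^{-2}\,\hat g(\zeta+jk,\lambda+j\omega).$$
The shift by $(k,\omega)$ preserves $Z$ and has the fundamental domain $[0,2\pi)\times[0,\omega)$. We apply (6) and integrate over the part of this domain outside $Z$. This gives
$$\iint_{Z^c}|\hat y|^2\le Ch^{-2}\iint|\hat g|^2.$$

The support condition gives $\|\partial_\lambda\hat y\|_{L^2}\le L\|\hat y\|_{L^2}$. Bounding $|\hat y|^2$ by its supremum on each unit interval in $\lambda$, we get
$$\iint_Z|\hat y|^2\le Ch^{1/m}\iint\big(|\hat y|^2+|\hat y||\partial_\lambda\hat y|\big)\le Ch^{1/m}L\iint|\hat y|^2.$$
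Choose $h=(2CL)^{-m}$, absorb this term, and apply Plancherel's theorem. ∎

### 3.2 Decaying solutions of the adjoint equation

Let $\zeta\in I$, and let $\nu$ be the zero given by Lemma 1. Then $1-K^*$ has a kernel. Dividing the components of a kernel vector by $(\bar\nu+j\omega)^2$, we obtain $\Psi$, normalized by $\|\Psi\|_{L^2}=1$, such that
$$\psi^\zeta_n(\tau)=e^{i(\zeta n-\bar\nu\tau)}\Psi(kn-\omega\tau)\qquad\text{solves}\qquad\ddot\psi=W\Delta\psi.$$
Since $|\bar\nu+j\omega|\ge c(1+|j|)$, the equation gives $|\Psi_j|\le C(1+|j|)^{-3}$. In particular $|\psi^\zeta_n(\tau)|+|\dot\psi^\zeta_n(\tau)|\le Ce^{-\gamma\tau}$ for $\tau\ge0$.

Let $L$ be an integer. For real Cauchy data $X=(X_n,X_n')_{|n|\le L}$, define
$$\Lambda_\zeta(X)=\sum_{|n|\le L}\Big(\overline{\psi_n^\zeta(0)}\,X_n'-\overline{\dot\psi_n^\zeta(0)}\,X_n\Big).$$

**Lemma 5.** *For large $L$, each wave in $\mathcal U$ has a subspace $E\subset\mathbb R^{2(2L+1)}$ of dimension at least $cL$ on which $\sup_{\zeta\in I}|\Lambda_\zeta(X)|\ge c\|X\|$.*

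*Proof.* Let $I_L=I\cap\frac{2\pi}{2L+1}\mathbb Z$, which has between $cL$ and $2L+1$ points. Consider the real-linear map
$$TX=(2L+1)^{-1/2}\big(\Lambda_\zeta(X)\big)_{\zeta\in I_L}.$$
Expand $\Psi$ in its Fourier series and apply the discrete Parseval identity to each term. This gives $\|T\|\le C\sum_j(1+|j|)^{-2}\le C$.

Next let $\mathcal E(\tau)=\sum_{|n|\le L}(|\psi_n^\zeta|^2+|\dot\psi_n^\zeta|^2)$. The normalization of $\Psi$ gives $\int_0^{2\pi/\omega}\mathcal E\,d\tau\ge cL$, and the equation gives $\dot{\mathcal E}\le C(\mathcal E+1)$. So $\mathcal E(0)\ge cL$ for large $L$, and the squared Hilbert–Schmidt norm of $T$ is at least $cL$.

Thus $T$ has at most $4L+2$ singular values, each at most $C$, and their squares sum to at least $cL$. At least $c'L$ of them therefore exceed a constant $c'>0$. Take for $E$ the span of the corresponding singular vectors. ∎

### 3.3 Two solutions close to the same wave

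Set $A=m+2$. We call the set $\{|n|\le3L,\ 0\le\tau\le L\}$ the *block*, and extend the elements of $E$ by zero to $|n|\le3L$.

**Proposition 1.** *Let $L$ be large. Suppose that two solutions $r,r'$ of the chain are both within $2L^{-A}$ of $R(kn-\omega\tau)$ on the block, for a wave in $\mathcal U$. Put $\delta=r-r'$, and suppose that $X=(\delta_n(0),\dot\delta_n(0))_{|n|\le3L}$ belongs to $E$. Then $\|X\|\le e^{-cL}$.*

*Proof.* For $|n|<3L$ we have $\ddot\delta=\Delta(\tilde W\delta)$, where $|\tilde W-W|\le CL^{-A}$ on the block. Also $|\delta_n|\le1$ on the block. So $\ddot\delta_n$, and by interpolation $\dot\delta_n$, are bounded for $|n|<3L$.

The Cauchy data vanish for $L<|n|\le3L$. Iterating the integral form of the equation gives
$$|\delta_n(\tau)|\le\frac{(C\tau^2)^q}{(2q)!}$$
at distance $q$ from $\{|n|\le L\}\cup\{|n|\ge3L\}$. Take $\tau_1=\kappa L$ with a small fixed $\kappa>0$. Then
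$$|\delta_n(\tau)|\le e^{-L}\qquad\text{for }|n|\in\{2L,2L+1\},\quad0\le\tau\le\tau_1.\tag{14}$$

Let $\chi(\tau)$ equal $1$ on $[0,\tau_1-1]$ and vanish outside $[-1,\tau_1]$, with first two derivatives bounded independently of $L$. Define $y_n=0$ for $|n|>2L$. For $|n|\le2L$ define
$$y_n=\chi\,\delta_n\quad(\tau\ge0),\qquad y_n=\chi\,\big(\delta_n(0)+\tau\dot\delta_n(0)\big)\quad(\tau\le0).$$

On $\tau<0$, the function $\mathcal Py$ has norm at most $C\|X\|$. On $\tau>0$,
$$\mathcal Py=\Delta\big((\tilde W-W)y\big)+F.$$
Here $F$ consists of bounded terms supported in $|n|\le 2L$, $\tau_1-1\le\tau\le\tau_1$, and of terms controlled by (14). Hence $\|F\|_\gamma\le e^{-cL}$. Lemma 4 gives
$$\|y\|_\gamma\le CL^m\big(L^{-A}\|y\|_\gamma+\|X\|+e^{-cL}\big),$$
and therefore $\|y\|_\gamma\le CL^m(\|X\|+e^{-cL})$.

By the adjoint equation,
$$\Lambda_\zeta(X)=-\int_0^{\tau_1}\sum_n\overline{\psi_n^\zeta}\,(\mathcal Py)_n\,d\tau.$$
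The decay of $\psi^\zeta$ and the Cauchy–Schwarz inequality now yield
$$|\Lambda_\zeta(X)|\le CL\big(L^{-A}\|y\|_\gamma+e^{-cL}\big)\le CL^{-1}\|X\|+CLe^{-cL}.$$
By Lemma 5, the supremum of the left side over $\zeta$ is at least $c\|X\|$. The claim follows for large $L$. ∎

### 3.4 The volume estimate

**Definition 3.** A site $n_0$ is *$(l,L)$-coherent at time $\tau_0$* if there is a wave in $\mathcal U_l$ with
$$|r_{n_0+n}(\tau_0+\tau)-R(kn-\omega\tau)|\le L^{-A}\qquad\text{for }|n|\le3L,\quad0\le\tau\le L.$$

Different sites may use unrelated waves and phases.

**Theorem 2.** *Fix $l$ and $B$. There are $c,C,L_0>0$ such that the following holds for all $L\ge L_0$, $M\ge20L$, $\tau_0\ge0$ and $N$. The set of initial states in $[-B,B]^{2N}$ for which at least $M$ sites are $(l,L)$-coherent at time $\tau_0$ has Lebesgue measure at most*
$$\exp\big(CN\log N-cML\big).$$

*Proof.* We may assume $M\le N$. By Liouville's theorem it suffices to estimate the image of this set at time $\tau_0$. We use the coordinates
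$$(r_1,\dots,r_N,\ \dot r_1,\dots,\dot r_{N-1},\ p_1),$$
which are related to $(r,p)$ by a linear map with determinant of modulus one. By (3), the image lies in a ball of radius $CN^{3/2}$.

Choose a finite subset of $\mathcal U_l$ such that, on the block, every wave in $\mathcal U_l$ is within $L^{-A}$ of a wave of the subset. By Lemma 1, it is enough to match $k$, $\omega$ and the Fourier coefficients $R_j$, $|j|\le L$, to accuracy $L^{-A-2}$. So the subset can be taken with at most $e^{CL\log L}$ elements.

Among the coherent sites we select, one after another, $q=\lceil M/(20L)\rceil$ sites whose blocks are disjoint and avoid the site $N$. This is possible because avoiding the site $N$ excludes at most $7L$ sites, and each choice excludes at most $13L$. We split the image into pieces according to these sites and to the waves of the finite subset that approximate the solution on their blocks. The number of pieces is at most $2^Ne^{CqL\log L}\le e^{CN\log N}$.

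Fix a piece. Let $E_1,\dots,E_q$ be the subspaces that Lemma 5 attaches to its blocks. They are mutually orthogonal. Suppose that two states of the piece differ by an element of $\mathbf E=E_1\oplus\dots\oplus E_q$. Then Proposition 1 applies in each block, and each component of the difference has norm at most $e^{-cL}$.

So every section of the piece parallel to $\mathbf E$ has volume at most $(2e^{-cL})^{\dim\mathbf E}\le e^{-c'qL^2}$. The projection of the piece on $\mathbf E^\perp$ has volume at most $e^{CN\log N}$. Fubini's theorem and the sum over the pieces conclude the proof. ∎

## 4. The Whitham zone for almost every datum

The estimate of Theorem 2 is much stronger than the concentration of smooth data, once $L$ exceeds a power of $\log N$.

**Theorem 3.** *Almost every datum has the following properties.*

*(i) Let $L=\lceil\log^4N\rceil$. For each $l$ and all sufficiently large $N$, fewer than $N/\log N$ sites are $(l,L)$-coherent at each integer time $0\le\tau_0\le e^N$.*

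*(ii) If the solution follows a field of waves, then no wave of the field is unstable.*

*Proof.* (i) Fix $\varphi$ and $\varkappa$. The data $\varphi+\varkappa\xi$ are bounded by a deterministic constant $B$. The vectors
$$\big(\cos(2\pi jn/N)+\sin(2\pi jn/N)\big)_{n},\qquad0\le j<N,$$
are orthogonal and have length $\sqrt N$. Condition on the $\xi_j$ with $j\notin[0,N)$. The initial state then has a density bounded by
$$\prod_{0\le j<N}\Big(2\varkappa\sqrt N\,e^{-\log^2(2+j)}\Big)^{-2}\le e^{CN\log^2N}.$$
Apply Theorem 2 with $M=N/\log N$ and sum over $\tau_0$. The probability that (i) fails at a given large $N$ is at most $\exp(CN\log^2N-cN\log^3N)$. The Borel–Cantelli lemma, applied for each $l$, proves (i).

(ii) We deduce this from (i), so the exceptional set does not depend on the field. Suppose that the field is unstable at some point. By Lemma 1, on a small rectangle $\Omega$ about that point it takes values in one set $\mathcal U_l$, and Definition 2 applies. Let $\sigma>0$ be its Hölder exponent on $\Omega$.

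Consider the integer pairs $(n_0,\tau_0)$ whose blocks, in slow variables, lie in $\Omega$. There are at least $cN^2$ of them. For each pair, freeze the field at $(n_0/N,\tau_0/N)$ and translate its profile by the value of $N\phi_N$ at that point. On the block, the frozen wave differs from the modulated one by at most
$$\eta_N'=CL\big(\eta_N+(L/N)^\sigma\big),$$
which is negligible. Let $z_n(\tau)$ be the difference between the solution and the frozen wave on the block.

Each space-time point lies in $O(L^2)$ blocks. By Definition 2, the average over the pairs of $\sum_n\int|z_n|^2d\tau$ is therefore at most $CL^2\eta_N'^2$. By (3), the average of $\sum_n\int|\dot z_n|^2d\tau$ is at most $CL^2$. Now
$$\sup_{n,\tau}|z_n|^2\le\sum_n\int\big(|z_n|^2+2|z_n||\dot z_n|\big)\,d\tau.$$
So the average of $\sup|z|^2$ is at most $CL^2\eta_N'=o(L^{-2A})$.

By Markov's inequality, all but a fraction $o(1)$ of the pairs are coherent. Hence at least $cN$ sites are coherent at some integer time $\tau_0\le CN$, for all large $N$ in the sequence. This contradicts (i). ∎

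We can now state the main result.

**Theorem 4.** *Let $V\in C^\infty(\mathbb R)$ with $V''>0$. For almost every datum, the following hold simultaneously for all strains $r_c$ with $(\log V'')''(r_c)\ne0$.*

*(a) If $V'''(r_c)\neq0$, the solution of (2) follows no Gurevich–Pitaevskii field issued from $r_c$.*

*(b) More precisely, if $V'''(r_c)\ne0$, then for each $\Lambda>1$ there is $k_0>0$, depending only on $V$, $r_c$ and $\Lambda$, such that the solution follows no field containing a wave with*
$$|\bar r-r_c|<k_0,\qquad0<|k|<k_0,\qquad\Lambda^{-1}k^2\le a\le\Lambda k^2,\qquad\operatorname{osc}R\le\Lambda a.$$

*(c) The solution follows no field that has a harmonic edge at the strain $r_c$ with wave number in $(0,\pi/2)$. By this we mean a sequence of points along which $\bar r\to r_c$, $0<a\to0$, $\operatorname{osc}R=O(a)$ and $|k|\to k_*\in(0,\pi/2)$.*

*Proof.* If $k_0$ is small, all the waves in (b) are unstable. Otherwise we could extract a sequence that contradicts Theorem 1(b). So (b) follows from Theorem 3(ii), and (a) follows from (b) and (7). In the same way, (c) follows from Theorems 1(a) and 3(ii). ∎

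**Remark 1.** Part (b) applies on arbitrarily small open sets. For any compact range of elliptic moduli, it excludes the whole corresponding part of the zone during a time after $t_c$ that does not depend on $\varepsilon$. Since $\varphi$ in Definition 1 is only required to be bounded, the theorem also covers small smooth random perturbations of step data.

**Example 1.** Let $V=\frac12r^2+\frac13g_3r^3+\frac14g_4r^4$ with $g_3^2<3g_4$. Then
$$(V'')^2\,\mathcal O=6g_4-4g_3^2-12g_3g_4r-18g_4^2r^2.$$
Theorem 4(a) applies to every breaking strain, with at most three exceptions. For any analytic convex $V$ other than the Toda and harmonic potentials, the exceptions form a discrete set.

**Example 2.** Suppose that $V''$ is a nonzero power of $|r|$, as for a polytropic gas or the Hertz chain. Then $V'''$ and $\mathcal O$ never vanish on the relevant half-line. Modifying $V$ outside compact subintervals, of which countably many suffice, we see that Theorem 4 applies at every strain to the solutions that stay in such a subinterval uniformly in $N$.

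## Conclusions

The obstruction $\mathcal O$ first appears in a formal computation, as the failure of conserved quantities to survive the perturbation. We have shown that it also governs the dynamics after the gradient catastrophe. Where it does not vanish, the weak waves of the Whitham zone are unstable, and almost no smooth datum produces them. Among chains with analytic convex potential, only the Toda chain can obey the Gurevich–Pitaevskii description at all of its generic breakings.

The result is negative, and it has limits. It does not identify what replaces the modulated wave, nor the weak limit of the solution. It does not exclude an approximation whose error decays as slowly as an inverse power of $|\log\varepsilon|$, and it says nothing about one prescribed datum.

It is also compatible with the simulations in [15]. The scalings of Section 2.3 suggest a growth rate of order $k^6$ in the fast time, which would be visible only in very long chains.

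Finally, our use of Liouville's theorem is finite-dimensional. Extending Theorem 3 to the scalar PDEs of [1] would require a quantitative substitute for it in infinite dimensions.

## References

[1] D. Masoero, A. Raimondo, *A deformation of the method of characteristics and the Cauchy problem for Hamiltonian PDEs in the small dispersion limit*, arXiv preprint (2012).

[2] B. Dubrovin, *On Hamiltonian perturbations of hyperbolic systems of conservation laws II*, Comm. Math. Phys. 267 (2006).

[3] B. Dubrovin, *On universality of critical behaviour in Hamiltonian PDEs*, Amer. Math. Soc. Transl. Ser. 2, 224 (2008).

[4] T. Claeys, T. Grava, *Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann–Hilbert approach*, Comm. Math. Phys. 286 (2009).

[5] G. B. Whitham, *Non-linear dispersive waves*, Proc. Roy. Soc. A 283 (1965).

[6] A. V. Gurevich, L. P. Pitaevskii, *Nonstationary structure of a collisionless shock wave*, Sov. Phys. JETP 38 (1974).

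[7] P. D. Lax, C. D. Levermore, *The small dispersion limit of the Korteweg–de Vries equation I–III*, Comm. Pure Appl. Math. 36 (1983).

[8] P. Deift, S. Venakides, X. Zhou, *New results in small dispersion KdV by an extension of the steepest descent method for Riemann–Hilbert problems*, Int. Math. Res. Not. (1997).

[9] S. Venakides, P. Deift, R. Oba, *The Toda shock problem*, Comm. Pure Appl. Math. 44 (1991).

[10] P. Deift, K. T.-R. McLaughlin, *A continuum limit of the Toda lattice*, Mem. Amer. Math. Soc. 131 (1998).

[11] G. A. El, M. A. Hoefer, *Dispersive shock waves and modulation theory*, Physica D 333 (2016).

[12] P. D. Lax, *On dispersive difference schemes*, Physica D 18 (1986).

[13] A.-M. Filip, S. Venakides, *Existence and modulation of traveling waves in particle chains*, Comm. Pure Appl. Math. 52 (1999).

[14] W. Dreyer, M. Herrmann, A. Mielke, *Micro–macro transition in the atomic chain via Whitham's modulation equation*, Nonlinearity 19 (2006).

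[15] W. Dreyer, M. Herrmann, *Numerical experiments on the modulation theory for the nonlinear atomic chain*, Physica D 237 (2008).

[16] W.-P. Düll, G. Schneider, *Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation*, J. Nonlinear Sci. 19 (2009).

[17] T. J. Bridges, A. Kostianko, S. Zelik, *Validity of the hyperbolic Whitham modulation equations in Sobolev spaces*, arXiv:2005.10564.

[18] B. Kabil, L. M. Rodrigues, *Spectral validation of the Whitham equations for periodic waves of lattice dynamical systems*, arXiv:1504.04982.

[19] E. Bukieda, B. de Rijk, *Nonlinear stability of periodic waves in the Korteweg–de Vries equation under localized perturbations*, arXiv:2607.08401.

[20] R. S. MacKay, P. G. Saffman, *Stability of water waves*, Proc. Roy. Soc. A 406 (1986).

[21] B. Deconinck, O. Trichtchenko, *High-frequency instabilities of small-amplitude solutions of Hamiltonian PDEs*, Discrete Contin. Dyn. Syst. 37 (2017).

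[22] A. Henrici, T. Kappeler, *Results on normal forms for FPU chains*, Comm. Math. Phys. 278 (2008).

[23] M. A. Hoefer, A. Vainchtein, *Whitham modulation equations for the regularized Boussinesq equation with cubic nonlinearity*, arXiv:2605.12900.

[24] R. Bowen, D. Ruelle, *The ergodic theory of Axiom A flows*, Invent. Math. 29 (1975).

[25] L. Hörmander, *On the theory of general partial differential operators*, Acta Math. 94 (1955).

[26] B. R. Hunt, T. Sauer, J. A. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

[27] G. Friesecke, A. Mikikits-Leitner, *Cnoidal waves on Fermi–Pasta–Ulam lattices*, J. Dynam. Differential Equations 27 (2015).

[28] I. C. Gohberg, M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, Amer. Math. Soc. (1969), Chapters IV–V.
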